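\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title[Well-posedness and entropy on Riemannian groupoids]{Well-posedness and expander entropy for Ricci flow on Riemannian groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{ppr}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\G}{\mathcal{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\begin{abstract}
We prove short time existence and uniqueness of the Ricci flow on every closed Riemannian groupoid which is complete and has bounded curvature, and we show that the Ricci curvature blows up at a finite maximal time. This removes the compactness assumption from a theorem of Hilaire. When the space of orbits is compact, we construct a scale invariant monotone entropy. It shows that expanding breathers are solitons. It also shows that a Type III solution with diameter $O(\sqrt t)$, in any dimension, approaches expanding solitons along a set of times of logarithmic density one.
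\end{abstract}

\maketitle

\section{Introduction}

A sequence of Ricci flows with bounded curvature may collapse. Lott \cite{lott1} showed that a subsequence still converges, to a Ricci flow on a closed Riemannian groupoid $(\G,M)$. To use such limits one needs a theory of the flow on groupoids. Hilaire \cite{hilaire} began this theory in the case where the space of orbits $W=M/\G$ is compact. His main theorem gives a unique maximal solution, whose curvature tensor blows up if the maximal time is finite. Related results for foliations are in \cite{bedulli}.

A pointed limit is complete, but its space of orbits need not be compact. In that case \cite{hilaire} has no existence theorem. Its uniqueness theorem assumes bounded curvature for both solutions, a volume growth condition, and a bound on the mean curvature form of a Haar system. Our first result needs only completeness and bounded curvature of the initial metric.

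\begin{thm}\label{main}
Let $(\G,M^n)$ be a closed groupoid and let $g_0$ be a complete $\G$-invariant metric with $|\Rm|\le K$. There are $T\ge c(n)/K$ and an invariant Ricci flow $g(t)$, $t\in[0,T)$, with $g(0)=g_0$, which is complete, has bounded curvature on compact time intervals, and satisfies the following.
\begin{enumerate}
\item If $\tilde g(t)$, $t\in[0,\tau]$, is any invariant Ricci flow with $\tilde g(0)=g_0$ whose Ricci curvature is bounded above, then $\tau<T$ and $\tilde g=g$.
\item If $T<\infty$, then $\sup_M|\Rm|(\cdot,t)\ge c(n)/(T-t)$, and the Ricci curvature is not bounded above on $M\times[0,T)$.
\end{enumerate}
\end{thm}

For compact $W$ the hypotheses on $g_0$ and $\tilde g$ are automatic, so this contains \cite[Theorem 1]{hilaire}. It extends to groupoids the theorems of Shi \cite{shi}, Chen--Zhu \cite{chenzhu} and \v{S}e\v{s}um \cite{sesum}. The proof never integrates over $W$. We estimate in balls of a fixed radius in the tangent spaces, and then take the supremum over their centers.

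We next consider compact $W$ and ask what happens when $T=\infty$. Hilaire extended Perelman's $\mathcal F$-functional to groupoids and classified the steady breathers. He also pointed to the cohomology class of the mean curvature form as an obstruction to a $\mathcal W$-functional. We show that in the expanding case there is no obstruction.

We describe a Haar system by an invariant density $\omega$ on the structural Lie algebra $\g$, which we call a \emph{weight}. Together with a metric it determines a measure $m$ on $W$ and a closed invariant one-form $\theta$. Put $\Ric_\theta=\Ric+\nabla\theta$. In Section~\ref{sec:entropy} we attach to $\g$ a number $\nu\in[0,n]$. To each invariant metric $g$ we attach a canonical, possibly degenerate, weight $\omega_g$, a bounded symmetric tensor $D\ge0$ and a function $P\ge0$. For $\sigma>0$ and $m(W)=1$ we set
\begin{equation}\label{W}
\mathcal W(g,\omega,\sigma)=\int_W\Big(\sigma(R+|\theta|^2)+\log\frac{\omega_g}{\omega}\Big)dm+\frac\nu2\log\sigma .
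\end{equation}
We call $g$ an \emph{expanding soliton} if, for some $\sigma>0$, each point has a neighborhood with a vector field $Y$ such that
\begin{equation}\label{soliton}
\Ric+\tfrac12\mathcal L_Yg+\frac{g}{2\sigma}=0 .
\end{equation}
An \emph{expanding breather} is a Ricci flow on $[t_1,t_2]$ with $g(t_2)=c\,\Psi^*g(t_1)$, where $c>1$ and $\Psi$ is a self-equivalence of the groupoid.

\begin{thm}\label{entropy}
Let $(\G,M)$ be a closed groupoid with compact connected space of orbits. The functional $\mathcal W$ is finite, and is invariant under scaling and self-equivalences. Under the equations
\begin{equation}\label{system}
\partial_tg=-2\Ric,\qquad \partial_t\log\omega=|\theta|^2-R-\dv\theta,\qquad \sigma'=1,
\end{equation}
it satisfies
\begin{equation}\label{monotone}
\frac{d\mathcal W}{dt}\ge\int_W\Big(2\sigma\Big|\Ric_\theta+\frac{g-D}{2\sigma}\Big|^2+P\Big)dm\ge0 .
\end{equation}
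Every expanding breather on $(\G,M)$ is an expanding soliton.
\end{thm}

\begin{thm}\label{blowdown}
Let $g(t)$, $t\ge0$, be a Ricci flow on a closed groupoid with compact connected space of orbits, for instance on a closed manifold. Suppose that for $t\ge1$
\begin{equation}\label{typeIII}
|\Rm|\le C_0/t,\qquad \diam(W,g(t))\le C_0\sqrt t .
\end{equation}
Then there is a set $S\subset[1,\infty)$ with $\frac1{\log L}\int_{S\cap[1,L]}\frac{dt}t\to1$ as $L\to\infty$ which has the following property. For any $t_j\in S$ with $t_j\to\infty$, a subsequence of $(\G,M,t_j^{-1}g(t_j))$ converges to an expanding soliton on a closed groupoid.
\end{thm}

For $\g=0$, the functional \eqref{W} is, up to a constant, the entropy of Feldman--Ilmanen--Ni \cite{fin}. Lott \cite{lott2} constructed an entropy for locally free abelian symmetries, and used it to prove convergence to homogeneous solitons on closed three-manifolds satisfying \eqref{typeIII}. Nilpotent symmetries were treated under additional assumptions in \cite{gindistreets,gindi}, and the corresponding solitons were studied in \cite{lafuente}. B\"ohm and Lafuente \cite{bl1} settled the homogeneous case.

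Our weight $\omega_g$ is a version of the $\beta$-volume of B\"ohm and Lafuente \cite{bl1,bl2}, which goes back to Kempf \cite{kempf} and Lauret \cite{lauret}. The inequality $P\ge0$ is essentially their estimate in \cite{bl2}. The new step is to combine it with the $\mathcal F$-functional, for an arbitrary structural Lie algebra and in the presence of singular orbits.

We leave two stronger statements open. We do not know whether one can take $S=[1,\infty)$ in Theorem~\ref{blowdown}. We also do not know whether completeness can replace the Ricci bound in Theorem~\ref{main}(1). For manifolds with positive injectivity radius, the latter is a recent theorem of Huang and Peng \cite{huangpeng}.

Section~\ref{sec:groupoids} collects the facts about groupoids that we use. Sections~\ref{sec:unique} and~\ref{sec:exist} prove Theorem~\ref{main}. Section~\ref{sec:entropy} proves Theorem~\ref{entropy} and Section~\ref{sec:blowdown} proves Theorem~\ref{blowdown}.

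\section{Riemannian groupoids}\label{sec:groupoids}

We keep the conventions of \cite[Section 2]{hilaire}. In particular, groupoids are effective, Hausdorff and closed, and we take $W$ connected. An invariant metric is \emph{complete} if the length metric it induces on $W$ is complete. Ricci flows are smooth up to the initial time.

\subsection{Exponential charts}
Let $g$ be complete with $|\Rm|\le1$, and let $B_x(r)$ be the ball of radius $r$ about the origin of $T_xM$. Following $\G$-geodesics gives locally defined diffeomorphisms from $B_x(1)$ into $M$, any two of which differ locally by an element of the pseudogroup \cite[Subsection 2.9]{hilaire}. So invariant tensors pull back to $B_x(1)$. The pulled back metric is in normal coordinates, and is uniformly equivalent to the Euclidean one.

Suppose that $v\in B_x(1)$ is sent to $y$ and that $|v|+r<1$. The exponential map at $v$ is then a local isometry of $B_y(r)$ onto the $r$-ball about $v$, and it preserves all pulled back tensors. For $r\le1/4$, at most $C(n)$ such balls cover $B_x(2r)$. Hence every invariant function $f\ge0$ satisfies
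\begin{equation}\label{cover}
\int_{B_x(2r)}f\,d\mu\le C(n)\sup_{y\in M}\int_{B_y(r)}f\,d\mu .
\end{equation}

Put $q=3(n+1)$. In Sections~\ref{sec:unique} and~\ref{sec:exist} we fix $r=r(n)\le1/8$ so that $B_x(4r)$ has harmonic coordinates in which the metric is uniformly positive and uniformly bounded in $W^{2,q}$ \cite{anderson}.

\subsection{The frame bundle}\label{sub:frame}
We use the following facts from \cite{salem}; see also \cite[Subsections 2.3, 2.4]{hilaire}. The local vector fields whose flows lie in the pseudogroup form a locally constant sheaf of Lie algebras, with stalks isomorphic to $\g$. They are Killing fields of every invariant metric. If $F$ is the orthonormal frame bundle of such a metric, then $Z=F/\G$ is a manifold and $W=Z/O(n)$. The map $F\to Z$ is a submersion. The lifts $\hat X_1,\dots,\hat X_k$ of a local basis of $\g$ give a basis of the tangent spaces of its fibers.

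The standard horizontal fields $H_i$ and the vertical fields $V_a$ of $F$ descend to $Z$ and span $TZ$. Invariant tensors correspond to $O(n)$-equivariant vector valued functions on $Z$, and covariant differentiation corresponds to the $H_i$. On these functions $\sum V_a^2$ acts as a constant matrix.

Take an invariant linear parabolic equation on $M$ with scalar principal symbol. Adding $\sum V_a^2$ and subtracting this matrix gives an equivariant parabolic system on $Z$ with the same equivariant solutions. This is the device of \cite[Section 4]{hilaire}. It solves the initial value problem when $W$ is compact. In general it solves the Dirichlet problem on smooth, relatively compact, $O(n)$-invariant domains of $Z$.

\subsection{Weights}\label{sub:weights}
Now let $W$ be compact. A \emph{weight} $\omega$ is a smooth, positive, invariant density on the flat bundle with fiber $\g$. An example is $\omega^0(X_1,\dots,X_k)=|\hat X_1\wedge\dots\wedge\hat X_k|$. All others are multiples of it by positive invariant functions, so weights correspond to the Haar systems of \cite{hilaire}. For a local basis of the sheaf $\g$, put
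\[
f=\log\omega(X_1,\dots,X_k),\qquad\theta=df .
\]
The form $\theta$ is independent of the basis and invariant.

The density $e^{-f}|\iota_{\hat X_1}\cdots\iota_{\hat X_k}d\mu_F|$ descends to a smooth measure on $Z$. We write $m$ for this measure and for its image on $W$. The frame bundles of two invariant metrics are equivariantly identified by the positive square root of their ratio. So, as $g$ and $\omega$ vary, $dm$ changes by the same factor as $d\mu_g/\omega$.

The horizontal lift of an invariant vector field $Y$ commutes with the $\hat X_i$ and descends to $Z$. Its divergence with respect to $m$ is $\dv_\theta Y:=\dv Y-\theta(Y)$. Therefore
\begin{equation}\label{stokes}
\int_W\dv_\theta Y\,dm=0 .
\end{equation}
We write $\Delta_\theta=\dv_\theta\nabla$. On invariant functions, this is the Laplacian of $Z$ weighted by $m$.

Along a Ricci flow, the equation for $\omega$ in \eqref{system} says that $e^{-f}$ solves the conjugate heat equation. It is thus a linear equation for the invariant function $\omega^0/\omega$, and it can be solved backward in time. It gives $\partial_t\,dm=(\dv_\theta\theta)\,dm$, so for smooth invariant functions $h$
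\begin{equation}\label{transport}
\frac d{dt}\int_Wh\,dm=\int_W(\partial_th-\langle dh,\theta\rangle)\,dm .
\end{equation}
In particular $m(W)$ is constant.

By Perelman's local computation \cite{perelman}, the function $H=R+2\dv\theta-|\theta|^2$ satisfies $\partial_tH+\Delta H-2\langle dH,\theta\rangle=2|\Ric_\theta|^2$. With \eqref{stokes} and \eqref{transport} this gives the formula of \cite[Theorem 2]{hilaire}:
\begin{equation}\label{F}
\mathcal F:=\int_W(R+|\theta|^2)\,dm=\int_W\tr\Ric_\theta\,dm,\qquad
\mathcal F'=2\int_W|\Ric_\theta|^2dm .
\end{equation}

\section{Uniqueness of the flow}\label{sec:unique}

We first treat solutions of bounded curvature, by using Kotschwar's energy \cite{kotschwar} in each exponential chart.

\begin{ppr}\label{unique}
Two invariant Ricci flows $g,\tilde g$ on $[0,\tau]$ with bounded curvature and the same complete initial metric coincide.
\end{ppr}

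\begin{proof}
Scale so that both curvatures are at most $1$. It suffices to prove equality for $t\le t_1(n)\le1$, and then to iterate. Shi's local estimates \cite{shi}, applied in the exponential charts of $g(0)$, bound the first derivatives of both curvature tensors by $Ct^{-1/2}$.

Put $h=g-\tilde g$, $A=\nabla-\tilde\nabla$ and $S=\Rm-\widetilde\Rm$. The pointwise inequalities of \cite[Subsection 1.1]{kotschwar} become
\begin{gather*}
|\partial_th|\le C|S|,\qquad|\partial_tA|\le C(t^{-1/2}|h|+|A|+|\nabla S|),\\
|\partial_tS-\Delta S-\dv U|\le C(|h|+t^{-1/2}|A|+|S|),
\end{gather*}
where $|U|\le C(t^{-1/2}|h|+|A|)$. Integrating the evolution equations of the two metrics and connections gives $|h|\le Ct$ and $|A|\le C\sqrt t$.

Let $\chi$ be a fixed radial cutoff function, supported in $B_x(2r)$ and equal to $1$ on $B_x(r)$. Using $d\mu_{g(t)}$, define
\[
\mathcal H=\frac1t\int\chi^2|h|^2,\quad\mathcal I=\frac1{\sqrt t}\int\chi^2|A|^2,\quad\mathcal S=\int\chi^2|S|^2,\quad\mathcal J=\int\chi^2|\nabla S|^2 .
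\]
Integration by parts and Young's inequality give
\begin{align*}
\mathcal H'&\le C\mathcal H+C\mathcal S,\\
\mathcal I'&\le C\mathcal H+\big(Ct^{-1/2}-\tfrac12t^{-1}\big)\mathcal I+\mathcal J,\\
\mathcal S'&\le C\mathcal H+Ct^{-1/2}\mathcal I-\mathcal J+C\int_{B_x(2r)}|S|^2 .
\end{align*}
Let $E_x=\mathcal H+\mathcal I+\mathcal S$ and $E=\sup_xE_x$. The function $E$ is bounded, and $E_x(t)\to0$ as $t\to0$. For $t\le t_1(n)$ the total coefficient of $\mathcal I$ is negative, so \eqref{cover} gives $E_x'\le CE$. Hence $E(t)\le C\int_0^tE$, and $E=0$.
\end{proof}

\begin{lma}\label{ricci}
Let $g(t)$, $0\le t<T<\infty$, be an invariant Ricci flow whose initial metric is complete with bounded curvature. If $\Ric\le\Lambda g$ for a constant $\Lambda>0$, then the curvature is bounded on $M\times[0,T)$.
\end{lma}

\begin{proof}
We apply three local estimates at the centers of the exponential charts of $g(0)$. None of them requires completeness.

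The first is \cite[Proposition 2.1]{chen}. It says that if the balls $B_{g(t)}(x,2r_0)$ are relatively compact, $\Ric\le(n-1)r_0^{-2}$ on them, and $R\ge-K$ initially, then $R(x,t)\ge-\max(K,Cr_0^{-2})$. Since $g(t)\ge e^{-2\Lambda T}g(0)$, it applies with a uniform $r_0$. So $R$ is bounded below and $|\Ric|$ is bounded. Scale so that $|\Ric|\le1$, and $|\Rm|\le1$ at time zero.

The second is \cite[Theorem 1]{kmw}. If these two bounds hold on a relatively compact ball $B_{g(0)}(x,1)$ up to time $t$, then $|\Rm|(x,t)\le C(n,t)$, where $C(n,t)$ is locally bounded for $t>0$. For $t<1$ we apply it after rescaling the time $t$ to $1$. This gives $|\Rm|\le C/t$ on $(0,T)$.

The third is \cite[Corollary 3.2]{chen}. On such a ball, a bound $C/t$ together with the initial curvature bound gives a bound for $|\Rm|(x,t)$ which depends only on $n$ and $C$.
\end{proof}

\section{Short time existence}\label{sec:exist}

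\begin{ppr}\label{exist}
If $g_0$ is a complete invariant metric with $|\Rm|\le1$, there is an invariant Ricci flow on $[0,\tau(n)]$ which starts at $g_0$ and satisfies $|\Rm|\le C(n)$.
\end{ppr}

\begin{proof}
Norms, derivatives and charts refer to $g_0$. For $\tau\le1$ and invariant tensors on $M\times[0,\tau]$, put
\[
\|f\|_0=\sup_x\|f\|_{L^q(B_x(r)\times[0,\tau])},\qquad\|u\|_2=\|\partial_tu\|_0+\sum_{i=0}^2\|\nabla^iu\|_0 .
\]
Since $q>n$, the second norm is equivalent to the supremum of the $W^{2,1}_q$ norms in the harmonic coordinates. If $u(0)=0$, we extend $u$ by zero to negative times. As $q>n+2$, the parabolic Sobolev embedding gives $\beta=\beta(n)>0$ with
\begin{equation}\label{embed}
\sup(|u|+|\nabla u|)\le C\tau^\beta\|u\|_2 .
\end{equation}

\emph{The linear equation.} Let $f$ be smooth and invariant, with $\|f\|_0<\infty$. We claim that for $\tau\le\tau(n)$ the problem
\[
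\partial_tu-\Delta u=f,\qquad u(0)=0
\]
has a unique smooth invariant solution with $\|u\|_2<\infty$, and that $\|u\|_2\le C\|f\|_0$.

In the harmonic coordinates, the leading coefficients of $\Delta$ are bounded in $C^1$, the first order ones in $L^\infty$ and the zeroth order ones in $L^q$. The local $L^q$ estimate \cite[Chapter IV]{lsu} and \eqref{cover} therefore give
\[
\|u\|_2\le C(\|f\|_0+\sup|u|)
\]
for any bounded solution. By \eqref{embed} the last term can be absorbed when $\tau$ is small. This proves the estimate and uniqueness.

Suppose that $f$ is supported over a compact subset of $W$. We solve the Dirichlet problems on an exhaustion of $Z$, as in Subsection~\ref{sub:frame}. By the maximum principle the solutions are bounded by $\tau\sup|f|$, so a subsequence converges smoothly to a bounded solution. For general $f$ we multiply by invariant cutoff functions, and pass to the limit using the uniform estimate and local regularity. This proves the claim.

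\emph{The Ricci--DeTurck equation.} Put $g=g_0+u$ and $\xi^k=g^{ij}(\Gamma(g)-\Gamma(g_0))^k_{ij}$. By \cite[Section 2]{shi}, the equation $\partial_tg=-2\Ric(g)+\mathcal L_\xi g$ has the form
\begin{gather*}
\partial_tu-\Delta u=-2\Ric(g_0)+N(u),\\
N(u)=(g^{ij}-g_0^{ij})\nabla_i\nabla_ju+N_1(u)*\nabla u*\nabla u+N_2(u)*\Rm(g_0).
\end{gather*}
Here $N_1,N_2$ are universal smooth functions near $0$, and $N_2(0)=0$. We have $\|\Ric(g_0)\|_0\le C\tau^{1/q}$. If $u,v$ vanish at $t=0$ and $\|u\|_2,\|v\|_2\le1$, then \eqref{embed} gives
\[
\|N(u)-N(v)\|_0\le C\tau^\beta\|u-v\|_2 .
\]
So for small $\tau=\tau(n)$, Picard iteration converges to an invariant solution with $\|u\|_2\le1$ and $|u|+|\nabla u|\le\frac12$. Since $u$ and $\nabla u$ are H\"older continuous and $g_0$ is smooth, local Schauder estimates show that $u$ is smooth on $M\times[0,\tau]$.

The function $w=|\Rm(g)|_g^2$ satisfies
\[
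\partial_tw\le\Delta_gw+\xi(w)+Cw^{3/2},\qquad w(\cdot,0)\le1 .
\]
In the harmonic coordinates this is a uniformly parabolic inequality in divergence form with bounded drift. Since $\|\Rm(g)\|_0\le C$, the function $w^{3/2}$ is uniformly bounded in $L^{n+1}$ on each chart. The local maximum principle up to the initial time \cite[Chapter III, \S8]{lsu} gives $w\le C(n)$.

\emph{The Ricci flow.} Decrease $\tau(n)$ so that $\tau\sup|\xi|<r$. The flow of $-\xi$ in $B_x(1)$ is then defined near the origin for $t\le\tau$. Pulling back $g$ by it gives a Ricci flow near $x$, with the same curvature bound. Arrows and changes of center induce local isometries of the charts which preserve $\xi$ and $g(t)$. Hence these local flows agree on overlaps and define an invariant flow on $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $T$ be the supremum of the $\tau$ for which there is a solution with bounded curvature on $[0,\tau]$. By Propositions~\ref{unique} and~\ref{exist}, we have $T\ge c(n)/K$, and these solutions define one flow on $[0,T)$. Each $g(t)$ is uniformly equivalent to $g_0$, and so is complete. Restarting at time $t$ and using uniqueness gives $T-t\ge c(n)/\sup_M|\Rm|(\cdot,t)$. Together with Lemma~\ref{ricci}, this proves (2).

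In (1), the flow $\tilde g$ has bounded curvature by Lemma~\ref{ricci}. So it agrees with $g$ where both are defined, and (2) forces $\tau<T$.
\end{proof}

\section{The entropy and expanding solitons}\label{sec:entropy}

From now on $W$ is compact.

\subsection{A filtration of the structural Lie algebra}
A basis $e_1,\dots,e_k$ of $\g$ and real numbers $a_1,\dots,a_k$ define a filtration $\g^s=\mathrm{span}\{e_j:a_j\ge s\}$. We call it \emph{admissible} if $[\g^s,\g^{s'}]\subset\g^{s+s'}$ for all $s,s'$. In terms of the structure constants, this means that
\begin{equation}\label{admissible}
c_{ij}^l\ne0\quad\Longrightarrow\quad a_l\ge a_i+a_j .
\end{equation}
The next lemma is a form of the optimal filtration of \cite{kempf,lauret,bl1}. We include a direct proof.

\begin{lma}\label{filtration}
There is a unique admissible filtration which minimizes $\sum(1-a_j)^2$. It is preserved by every automorphism $\varphi$ of $\g$, and
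\[
a_j\ge0,\qquad\sum a_j^2=\sum a_j,\qquad\int_0^\infty\log\big|\det(\varphi|_{\g^s})\big|\,ds=\log|\det\varphi| .
\]
\end{lma}

\begin{proof}
For a fixed basis, \eqref{admissible} defines a closed convex cone in $\mathbb R^k$. Only finitely many cones occur, so a minimizer exists. Any two filtrations have a common adapted basis, so the minimizer is unique by strict convexity. It is therefore preserved by automorphisms, and each $\g^s$ is an ideal.

Thus $c_{ij}^l\ne0$ also implies $a_l\ge\max(a_i,a_j)$. It follows that the numbers $\max(a_j,0)$ satisfy \eqref{admissible}, and minimality gives $a_j\ge0$. Rescaling the $a_j$ gives $\sum(1-a_j)a_j=0$.

For real $b$, let $\g_b$ be the sum of the real generalized eigenspaces of $\varphi$ for eigenvalues of modulus $e^b$. This is a grading of the Lie algebra, and each $\g^s$ is a graded subspace. Choose an adapted basis with $e_j\in\g_{b_j}$. Then $a_j+\epsilon b_j$ satisfies \eqref{admissible} for all real $\epsilon$. Hence $\sum a_jb_j=\sum b_j$, which is the last identity.
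\end{proof}

We fix this filtration and an adapted basis $e_1,\dots,e_k$. Put
\[
\nu=n-\sum a_j,\qquad\n=\mathrm{span}\{e_j:a_j>0\}.
\]
By \eqref{admissible}, the ideal $\n$ is nilpotent. A local basis $X_1,\dots,X_k$ of the sheaf $\g$ is \emph{standard} if it has the same structure constants as $e_1,\dots,e_k$. For such a basis and $s>0$, let $v_s=|\bigwedge_{a_j\ge s}X_j|_g$, an empty product having norm $1$. Define
\[
\omega_g(X_1,\dots,X_k)=\exp\int_0^\infty\log v_s\,ds .
\]
By Lemma~\ref{filtration}, this transforms as a density under a change of standard basis. So $\omega_g$ is a continuous, nonnegative, invariant density on $\g$. It is natural under self-equivalences.

Call a point \emph{regular} if no nonzero element of $\n$ vanishes there. These are the points where $\omega_g>0$, and they do not depend on the metric.

Regular points exist. Indeed, near a point $x$ where the values of $\n$ span a space of maximal dimension, they span a subbundle $V$. Suppose that $X\in\n$ vanishes at $x$. The skew endomorphism $\nabla X(x)$ has image in $V_x$, so it vanishes on $V_x^\perp$. On $V_x$ it is induced by $-\mathrm{ad}\,X$, so it is nilpotent, and hence zero. Thus the Killing field $X$ is zero.

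At a regular point let $\Pi_s$ be the orthogonal projection onto the space $V_s$ of values of $\g^s$. We put $D=\int_0^\infty\Pi_s\,ds$, and also regard it as a symmetric $2$-tensor. Its nonzero eigenvalues are the positive $a_j$, so
\begin{equation}\label{norm}
|D|^2=\tr D=n-\nu,\qquad|g-D|^2=\nu .
\end{equation}

\begin{exam}
If $\g$ is abelian, then all $a_j=1$ and $D$ is the projection onto the orbits. For the three-dimensional Heisenberg algebra the $a_j$ are $\frac23,\frac23,\frac43$. With $n=3$ this gives $\nu=\frac13$, which matches the volume growth $t^{\nu/2}=t^{1/6}$ of the Nil solution.
\end{exam}

\subsection{The Laplacian of the canonical weight}
On the regular set, let $\alpha$ be the invariant closed form $d\log\omega_g(X_1,\dots,X_k)$.

Fix a regular point $x$. Choose a basis $X_l$ of $\n$ which is adapted to the filtration and orthonormal at $x$. This changes each $\log v_s$ only by a constant. Extend the vectors $E_l=X_l(x)$ to an orthonormal basis $E_1,\dots,E_n$, and number the $a_i$ so that $DE_i=a_iE_i$. Put $b^l_{ij}=\langle\nabla_{E_i}X_l,E_j\rangle$, which is skew in $i,j$.

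\begin{lma}\label{laplacian}
The function $P:=\dv\alpha+\langle\Ric,D\rangle$ is given at $x$ by
\begin{equation}\label{P}
P=\sum_{l,i,j}(a_l-a_i-a_j)_+\,(b^l_{ij})^2\ge0 .
\end{equation}
Moreover, $\langle\nabla\theta,D\rangle=\langle\alpha,\theta\rangle$ for every invariant one-form $\theta$.
\end{lma}

\begin{proof}
Fix $s>0$. Call an index vertical if $a_i\ge s$, and horizontal otherwise. Let $G$ be the Gram matrix of the vertical fields $X_l$. Since $\Delta X_l=-\Ric(X_l)$, we have at $x$
\[
\Delta\log v_s+\langle\Ric,\Pi_s\rangle=\sum_{l\text{ vertical}}|\nabla X_l|^2-\tfrac12|\nabla G|^2 .
\]

Suppose that $i$ is horizontal and $j,l$ are vertical. Since $[X_j,X_l]$ is vertical, $b^l_{ij}=b^j_{il}$, and so
\begin{equation}\label{mixed}
E_i(G_{jl})=2b^l_{ij}.
\end{equation}
Hence the terms with exactly one horizontal index cancel.

For three vertical indices, the Killing equation gives
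\[
E_i(G_{jl})=c_{ij}^l+c_{il}^j,\qquad2b^l_{ij}=c_{ij}^l+c_{il}^j+c_{lj}^i .
\]
When these are squared and summed, each cross term is a multiple of $\sum_i\tr(\mathrm{ad}\,X_i|_{\g^s})^2$, which is zero by nilpotency. So these terms contribute $(\frac34-1)\sum(c_{ij}^l)^2$. The only other terms are the $(b^l_{ij})^2$ with $i,j$ horizontal. Integrating in $s$, we obtain
\[
P=\sum_{l,i,j}\big(a_l-\max(a_i,a_j)\big)_+(b^l_{ij})^2-\frac14\sum_{a_i,a_j,a_l>0}\min(a_i,a_j)\,(c_{ij}^l)^2 .
\]
If $a_i,a_j>0$ and $a_l>\max(a_i,a_j)$, then $b^l_{ij}=\frac12c_{ij}^l$ by \eqref{admissible}, and this vanishes unless $a_l\ge a_i+a_j$. This proves \eqref{P}.

Finally, $\theta^\sharp$ commutes with the $X_l$. So, summing over vertical indices,
\[
\langle\nabla\theta,\Pi_s\rangle=\sum_l\langle\nabla_{\theta^\sharp}X_l,X_l\rangle=\theta^\sharp(\log v_s).
\]
Integration in $s$ gives the last assertion.
\end{proof}

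The singular orbits contribute with a favorable sign, as we now show.

\begin{lma}\label{integral}
For any weight $\omega$, the function $\psi=\log(\omega_g/\omega)$ is integrable. In particular the regular set has full measure and is dense. Moreover,
\[
\int_W\langle\Ric_\theta,D\rangle\,dm\ge\int_WP\,dm .
\]
\end{lma}

\begin{proof}
The function $e^\psi$ is continuous and vanishes exactly off the regular set. On the regular set $d\psi=\alpha-\theta$, so Lemma~\ref{laplacian} gives
\begin{equation}\label{deltapsi}
\Delta_\theta\psi=P-\langle\Ric_\theta,D\rangle-\dv_\theta\theta\ge-C .
\end{equation}
Let $\kappa$ be a smooth convex function with $\kappa(s)=0$ for $s\le-1$ and $\kappa(s)=s$ for $s\ge1$. The functions $\psi_j=\kappa(\psi+j)-j$ are smooth, decrease to $\psi$, and satisfy $\Delta_\theta\psi_j\ge-C$. Each component of the closed manifold $Z$ maps onto $W$. Green's formula on these components shows that the mean of $\psi_j$ is at least $\max\psi-C'$. Hence $\psi$ is integrable.

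Now multiply \eqref{deltapsi} by $\chi_j=\kappa'(\psi+j)$ and integrate. By \eqref{stokes},
\[
\int\chi_j\Delta_\theta\psi\,dm=-\int\kappa''(\psi+j)|\nabla\psi|^2dm\le0 .
\]
Thus $\int\chi_jP\,dm\le\int\chi_j(\langle\Ric_\theta,D\rangle+\dv_\theta\theta)\,dm$. The integrand on the right is bounded and $\int\dv_\theta\theta\,dm=0$. Letting $j\to\infty$ finishes the proof.
\end{proof}

\subsection{The equality case}

\begin{lma}\label{rigid}
Suppose that for some weight and some $\sigma>0$ we have, on the regular set,
\begin{equation}\label{equality}
\Ric_\theta+\frac{g-D}{2\sigma}=0,\qquad P=0 .
\end{equation}
Then every point is regular and $g$ is an expanding soliton. Near each $x$ there is a solution $Y$ of \eqref{soliton} with $Y=\theta^\sharp$ and $\nabla Y=\nabla\theta-D/2\sigma$ at $x$. These local solutions agree modulo $\n$, on overlaps and under the groupoid.
\end{lma}

\begin{proof}
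The tensor $D=g+2\sigma\Ric_\theta$ extends smoothly to $M$ with constant eigenvalues. So its image is a smooth distribution $V$. Let $v$ be the norm of the wedge product of a local basis of $\n$. On the regular set, $d\log v$ vanishes along $V$ because $\n$ is unimodular. Along $V^\perp$ it is minus the mean curvature of $V$. Hence $|\nabla v^2|\le Cv^2$ locally, first on the regular set and then everywhere by density. So $v$ has no zeros.

By \eqref{P}, we have $b^l_{ij}=0$ whenever $a_l>a_i+a_j$. Let $\n=\bigoplus\n_a$ be the splitting of the filtration which is orthogonal at a given point. We use three cases of this vanishing.
\begin{enumerate}
\item Taking $a_i=a_j=0$ shows that $V^\perp$ is integrable.
\item Taking $a_i=0<a_j$ and using \eqref{mixed} shows that the splitting is constant along the leaves of $V^\perp$.
\item Taking $a_i,a_j>0$ shows that $[\n_a,\n_{a'}]\subset\n_{a+a'}$.
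\end{enumerate}
Thus a local leaf $L$ through $x$ determines a derivation $\delta$ of $\n$, equal to $a$ on $\n_a$.

A point near $x$ is uniquely of the form $\exp(X)y$, with $X\in\n$ small and $y\in L$. Here $\exp(X)$ is the time one flow. Put
\[
\phi_s(\exp(X)y)=\exp(e^{s\delta}X)y .
\]
Along $L$ the differential of $\phi_s$ is $e^{sD}$. Also $\phi_s$ conjugates the local action of $\n$ to itself, and this action preserves $g$ and $D$. It follows that $\phi_s^*g=g(e^{sD}\cdot,e^{sD}\cdot)$. So the generator $Y_L$ satisfies $\mathcal L_{Y_L}g=2D$, and $Y=\theta^\sharp-Y_L/2\sigma$ solves \eqref{soliton}.

An element $h$ of the pseudogroup sends $Y_L$ to $Y_{hL}$. Nearby leaves differ by some $\exp(X)$, and $Y_L$ normalizes $\n$. Hence the fields $Y_L$ agree modulo $\n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{entropy}]
Lemma~\ref{integral} shows that $\mathcal W$ is finite. Invariance under self-equivalences follows from the naturality of $\omega_g$. The scaling $(g,\omega,\sigma)\mapsto(cg,c^{n/2}\omega,c\sigma)$ fixes $m$ and $\sigma\mathcal F$, and adds $-\frac\nu2\log c$ to $\psi$. So it fixes $\mathcal W$.

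Under \eqref{system} we have $\partial_t\log\omega_g=-\langle\Ric,D\rangle$. By Lemma~\ref{laplacian}, on the regular set
\[
\partial_t\psi-\langle d\psi,\theta\rangle=R+\dv\theta-\langle\Ric,D\rangle-\langle\alpha,\theta\rangle=\langle\Ric_\theta,g-D\rangle .
\]
The right side is bounded. Applying \eqref{transport} to $\psi_j$ and letting $j\to\infty$ gives
\[
\frac d{dt}\int_W\psi\,dm=\int_W\langle\Ric_\theta,g-D\rangle\,dm .
\]
Together with \eqref{F} and \eqref{norm}, this yields
\begin{align*}
\frac{d\mathcal W}{dt}&=\int_W\Big(2\sigma|\Ric_\theta|^2+\langle\Ric_\theta,2g-D\rangle+\frac\nu{2\sigma}\Big)dm\\
&=\int_W\Big(2\sigma\Big|\Ric_\theta+\frac{g-D}{2\sigma}\Big|^2+\langle\Ric_\theta,D\rangle\Big)dm .
\end{align*}
Now \eqref{monotone} follows from Lemma~\ref{integral}.

Suppose that $g(t_2)=c\,\Psi^*g(t_1)$ with $c>1$. Choose $\sigma(t)=t-t_0>0$ so that $\sigma(t_2)=c\,\sigma(t_1)$. Given a weight of mass one at time $t_2$, solve \eqref{system} backward and form $c^{n/2}\Psi^*\omega(t_1)$. This is again a weight of mass one for $g(t_2)$.

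In terms of $u=\omega^0/\omega$, this operation is linear. By the Harnack inequality, conservation of mass and parabolic estimates, its image lies in a $C^\infty$-bounded set of functions with a common positive lower bound. The Ces\`aro means of an orbit therefore subconverge to a fixed point. For the corresponding solution, $\mathcal W(t_1)=\mathcal W(t_2)$. Thus \eqref{equality} holds for all $t\in[t_1,t_2]$, and Lemma~\ref{rigid} applies.
\end{proof}

\section{Blowdown limits}\label{sec:blowdown}

Let $\mathcal C$ be the class of Ricci flows on closed $n$-dimensional groupoids with compact connected space of orbits which are defined and satisfy \eqref{typeIII} for all $t>0$. For a flow $\mathcal X$ with metrics $g(t)$, let $\mathcal X_s$ be the flow $e^{-s}g(e^st)$.

We use Lott's compactness theorem \cite[Section 5]{lott1}. It says that a sequence of flows which satisfy \eqref{typeIII} on intervals exhausting $(0,\infty)$ subconverges to an element of $\mathcal C$. The limit is built from exponential charts centered on a net, so the construction applies to sequences of groupoids as well as manifolds. After passing to equivalent groupoids, convergence means the following.
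\begin{enumerate}
\item All the groupoids have the same space of units, a finite disjoint union of balls, and a fixed compact subset of it meets all their orbits.
\item The flows converge smoothly on compact sets.
\item The sets of arrows converge, as closed sets of $1$-jets, in the local Hausdorff sense.
\end{enumerate}

The entropy of a collapsing flow may tend to infinity. We show that this forces a change in the structural Lie algebra. For $\mathcal X\in\mathcal C$ put $\iota(\mathcal X)=(\dim\g,\dim\Der\g)$, and order these pairs lexicographically. Since $\dim\g\le n(n+1)/2$, only finitely many occur.

\begin{ppr}\label{degenerate}
Let $\mathcal X\in\mathcal C$, and suppose that $\mathcal X_{s_j}\to\mathcal X'$ with $s_j\to\infty$. Then $\iota(\mathcal X')\ge\iota(\mathcal X)$. If equality holds, the time one metric of $\mathcal X'$ satisfies \eqref{equality} with $\sigma=1$ for some weight.
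\end{ppr}

\begin{proof}
We pass to subsequences freely. A subscript $j$ refers to $\mathcal X_{s_j}$, and a prime to $\mathcal X'$.

\emph{The Lie algebras.} On each ball of the space of units, choose a basis of $\g_j\cong\g$ whose $1$-jets at the center are orthonormal. By the Killing equation, these bases converge smoothly to $k$ independent Killing fields. Their flows lie in the limit pseudogroup, so $\dim\g'\ge k$.

If $\dim\g'=k$, the bracket of $\g'$ lies in the closure of the $GL(k,\mathbb R)$-orbit of the bracket of $\g$. This orbit is semialgebraic of dimension $k^2-\dim\Der\g$. So it is embedded, and its boundary consists of orbits of smaller dimension. This proves the inequality.

Assume from now on that equality holds. Then the limit bracket lies in the orbit itself. After changing the bases by a sequence of matrices which converges in $GL(k,\mathbb R)$, we have standard bases of $\g_j$ converging to a standard basis of $\g'\cong\g$. In these bases $\omega_{g_j}\to\omega_{g'}$ locally uniformly. Also $D_j\to D'$ and $P_j\to P'$ locally uniformly on the regular set of $\mathcal X'$.

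\emph{The measures.} We identify the time one frame bundles as in Subsection~\ref{sub:weights}. Let $p$ be a frame, and let $\Sigma$ be a small disc through $p$ complementary to the lifts of $\g'$. We claim that some fixed neighborhood of $p$ in $\Sigma$ injects into $Z_j$ for all large $j$.

If not, there are distinct $p_j,\tilde p_j\in\Sigma$ tending to $p$ which are related by local isometries $h_j$ in the $j$th pseudogroup. Let $\epsilon_j$ be the distance between these frames. An isometry is determined smoothly by its $1$-jet, through the exponential map. So, in coordinates, $(h_j-\mathrm{id})/\epsilon_j$ converges to a Killing field $X$, and the powers $h_j^{[s/\epsilon_j]}$ converge to its flow for small $s$. Hence $X\in\g'$. But $\hat X(p)$ is a nonzero vector tangent to $\Sigma$, which is a contradiction.

Let $\omega^0_j$ be the weight defined by the time one frame bundle, and let $m^0_j(t)$ be its measure for $g_j(t)$. By the claim, the image in $W_j$ of any fixed nonempty open set of units has $m_j^0(t)$-measure bounded below. A fixed finite collection of such discs maps onto $Z_j$, so the total mass is bounded above. Both bounds are locally uniform in $t$.

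\emph{The entropy.} On $\mathcal X$, solve the equation for $\omega$ backward from times tending to infinity, with mass one. The Harnack inequality gives a limiting solution $\omega(t)$ on $(0,\infty)$. Let $\omega_j$ be its rescalings.

The invariant functions $u_j=\omega_j^0/\omega_j$ are positive, and they solve linear backward parabolic equations with smoothly converging coefficients. The diameters are bounded, so for $t'<t$ the Harnack inequality gives
\[
\sup u_j(\cdot,t)\le C(t,t')\inf u_j(\cdot,t').
\]
Since $\int u_j\,dm_j^0=1$ at every time, the $u_j$ are bounded above and away from zero on compact time intervals. Hence $\omega_j$ converges smoothly to a weight $\omega'$.

It follows that $\mathcal F_j$ and $\log(\omega_{g_j}/\omega_j)$ are bounded above at time one. By scale invariance, $\mathcal W(g(t),\omega(t),t)$ is bounded above along $t=e^{s_j}$. It is monotone, so it has a finite limit as $t\to\infty$. By \eqref{monotone},
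\[
\int_1^2\!\!\int_{W_j}\Big(2t\Big|\Ric_{\theta_j}+\frac{g_j-D_j}{2t}\Big|^2+P_j\Big)dm_j\,dt\longrightarrow0 .
\]
The integrands converge locally uniformly on the regular set of $\mathcal X'$, and open sets have measure bounded below. So the limiting integrand vanishes there for $t\in[1,2]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{blowdown}]
We first measure the failure to be a soliton. Fix a small $r=r(n,C_0)>0$. By a \emph{chart} of a flow we mean the metric on the closed $r$-ball of $\mathbb R^n$ given by an exponential chart at time one and an orthonormal frame. By Shi's estimates, the charts of flows which satisfy \eqref{typeIII} for $t\ge\frac12$ lie in a set $\mathcal K$ which is compact in the smooth topology. We fix a distance function on $\mathcal K$.

For a large constant $A$, let $\mathcal K_A\subset\mathcal K$ consist of the metrics which admit a solution $Y$ of \eqref{soliton} with $\sigma=1$ and $|Y|+|\nabla Y|\le A$ at the origin. Equation \eqref{soliton} implies $\nabla^2Y=\Rm*Y+\nabla\Ric*g$, so all derivatives of $Y$ are then bounded. Hence $\mathcal K_A$ is closed.

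Let $e(\mathcal X)$ be the largest distance from a chart of $\mathcal X$ to $\mathcal K_A$. This function is bounded. Under convergence of flows the sets of charts converge in the Hausdorff sense, so $e$ is continuous. Likewise $e(\mathcal X_s)$ is continuous in $s$.

We choose $A=A(n,C_0)$ so that $e(\mathcal X)=0$ whenever $\mathcal X\in\mathcal C$ satisfies \eqref{equality} with $t=\sigma=1$. To see that this is possible, note that \eqref{equality} and \eqref{norm} bound $|\nabla\theta|$. The identity $\int|\theta|^2dm=\int\dv\theta\,dm$ and the diameter bound then control $|\theta|$. The local fields of Lemma~\ref{rigid} differ by sections of a constant sheaf on the ball, so they can be patched to a single field with the required bound at the origin.

Call $\mathcal X\in\mathcal C$ \emph{bad} if for some $\epsilon>0$
\[
\int_0^Le(\mathcal X_s)\,ds\ge\epsilon L\qquad\text{for all }L>0 .
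\]
A bad flow has $e(\mathcal X)>0$. Let $\mathcal Y$ be either the given flow or an element of $\mathcal C$, and suppose that
\begin{equation}\label{average}
\limsup_{L\to\infty}\frac1L\int_1^Le(\mathcal Y_s)\,ds>\epsilon>0 .
\end{equation}
We claim that $\mathcal Y_{s_j}$ converges to a bad flow for some $s_j\to\infty$.

Indeed, the function $\Phi(L)=\int_1^L(e(\mathcal Y_s)-\epsilon)\,ds$ is Lipschitz and unbounded above. Choose $L_j>j$ with $\Phi(L_j)\ge\Phi(j)+j$, and let $s_j$ minimize $\Phi$ on $[j,L_j]$. Then $L_j-s_j\to\infty$, and $\Phi(s_j+L)\ge\Phi(s_j)$ for $0\le L\le L_j-s_j$. So every subsequential limit of $\mathcal Y_{s_j}$ is bad.

Suppose that bad flows exist, and take one, $\mathcal X$, with $\iota(\mathcal X)$ maximal. It satisfies \eqref{average} for some $\epsilon$, so it has a bad blowdown limit $\mathcal X'$. By maximality, equality holds in Proposition~\ref{degenerate}. Hence $e(\mathcal X')=0$, which is a contradiction.

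So there are no bad flows, and the given flow $\mathcal Y$ satisfies
\[
\frac1L\int_1^Le(\mathcal Y_s)\,ds\to0 .
\]
Since $e\ge0$, there is a set of $s$ of density one along which $e(\mathcal Y_s)\to0$. Let $S$ be its image under $s\mapsto e^s$. For $t_j\in S$ with $t_j\to\infty$, a subsequence of the rescaled flows converges. Every chart of the limit lies in $\mathcal K_A$, so its time one metric is an expanding soliton.
\end{proof}

\begin{thebibliography}{99}

\bibitem{anderson} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).

\bibitem{bedulli} L. Bedulli, W. He and L. Vezzoni, \emph{Second order geometric flows on foliated manifolds}, arXiv:1505.03258.

\bibitem{bl1} C. B\"ohm and R. Lafuente, \emph{Immortal homogeneous Ricci flows}, Invent. Math. 212 (2018).

\bibitem{bl2} C. B\"ohm and R. Lafuente, \emph{Non-compact Einstein manifolds with symmetry}, J. Amer. Math. Soc. 36 (2023).

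\bibitem{chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).

\bibitem{chenzhu} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

\bibitem{fin} M. Feldman, T. Ilmanen and L. Ni, \emph{Entropy and reduced distance for Ricci expanders}, J. Geom. Anal. 15 (2005).

\bibitem{gindi} S. Gindi, \emph{Ricci flows with nilpotent symmetry and zero bundle curvature}, preprint.

\bibitem{gindistreets} S. Gindi and J. Streets, \emph{Structure of collapsing solutions to generalized Ricci flow}, J. Geom. Anal. 31 (2021).

\bibitem{hilaire} C. Hilaire, \emph{Ricci flow on Riemannian groupoids}, arXiv:1411.6058.

\bibitem{huangpeng} S. Huang and Z. Peng, \emph{Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.

\bibitem{kempf} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

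\bibitem{kotschwar} B. Kotschwar, \emph{An energy approach to the problem of uniqueness for the Ricci flow}, Comm. Anal. Geom. 22 (2014).

\bibitem{kmw} B. Kotschwar, O. Munteanu and J. Wang, \emph{A local curvature estimate for the Ricci flow}, J. Funct. Anal. 271 (2016).

\bibitem{lsu} O. Ladyzhenskaya, V. Solonnikov and N. Ural'tseva, \emph{Linear and quasi-linear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem{lafuente} R. Lafuente and A. Thompson, \emph{Expanding Ricci solitons and Higgs bundles}, preprint.

\bibitem{lauret} J. Lauret, \emph{Einstein solvmanifolds are standard}, Ann. of Math. 172 (2010).

\bibitem{lott1} J. Lott, \emph{On the long-time behavior of type-III Ricci flow solutions}, Math. Ann. 339 (2007).

\bibitem{lott2} J. Lott, \emph{Dimensional reduction and the long-time behavior of Ricci flow}, Comment. Math. Helv. 85 (2010).

\bibitem{perelman} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

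\bibitem{salem} E. Salem, \emph{Riemannian foliations and pseudogroups of isometries}, Appendix D in P. Molino, \emph{Riemannian foliations}, Birkh\"auser, 1988.

\bibitem{sesum} N. \v{S}e\v{s}um, \emph{Curvature tensor under the Ricci flow}, Amer. J. Math. 127 (2005).

\bibitem{shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

\end{thebibliography}

\end{document}
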